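# Localization of random surfaces with general even potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sellke proved that gradient random surfaces on $\mathbb Z^d$, $d\ge3$, are localized when the even potential satisfies $U'(s)\ge\min(\varepsilon s,(1+\varepsilon)/s)$ for $s>0$. We remove the derivative condition. With zero boundary values, the heights are tight, uniformly in the domain, whenever $U$ is nondecreasing on $[0,\infty)$ and $e^{-U}$ is integrable. This covers the hammock potential and all even convex potentials. By a second method we also remove monotonicity, in infinite volume: a translation-invariant Gibbs measure for the heights exists for every even $U$ with $\int(e^{-dU}+e^{-2dU})<\infty$. This proves the infinite-volume form of the Brascamp–Lieb–Lebowitz conjecture.

## 1. Introduction

For a finite set $\Lambda\subset\mathbb Z^d$, let $E_\Lambda$ be the set of edges meeting $\Lambda$. Write $\nabla_e\phi$ for the increment of $\phi$ along $e$, in a fixed orientation. Given even potentials $U_e$, the random surface with zero boundary values is
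$$
\mu_\Lambda(d\phi)\propto\exp\Big(-\sum_{e\in E_\Lambda}U_e(\nabla_e\phi)\Big)\prod_{x\in\Lambda}d\phi_x,\qquad \phi=0\text{ off }\Lambda .
$$

*Localization* has two standard meanings. In finite volume, it means that $\phi_v$ is tight as $\Lambda$ varies. In infinite volume, it means that there is a Gibbs (DLR) measure for the heights themselves, and not only for their gradients.

Brascamp, Lieb and Lebowitz [BLL] conjectured localization in $d\ge3$ for very general $U_e=U$, perhaps for every even $U:\mathbb R\to\mathbb R$ with
$$
\int e^{-aU}<\infty\quad\text{for all }a>0. \tag{1}
$$
See also [V, Open Problem 1]. A well-known test case with hard constraints is the *hammock potential*, equal to $0$ on $[-1,1]$ and $+\infty$ elsewhere.

### Previous results

Localization in $d\ge3$ is known for:

- uniformly convex $U$ [BLL];
- $U(s)=|s|$ [BFL], and $U(s)=(1+s^2)^a$ with $0<a\le1/2$ [BS, Y];
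- convex $U$ with $U''>0$ almost everywhere, on the torus [MaP];
- degenerate convex $U$ with $U''(s)\asymp|s|^{r-2}$ at infinity, where $r>2$ [D].

The broadest nonperturbative result for nonconvex potentials is due to Sellke [S, Theorem 1.1]. He proved tightness on all percolation-transient graphs when
$$
U_e'(s)\ge\min\big(\varepsilon s,(1+\varepsilon)/s\big)\qquad(s>0). \tag{2}
$$
More recently, Buchholz, Cotar and Schweiger [BCS] obtained Brascamp–Lieb inequalities when $U'(s)\ge as$, and Gaussian scaling limits when $U''$ is also bounded. Their class lies inside (2). Their paper also surveys the perturbative nonconvex results.

For integer heights, localization at zero slope is expected in all $d\ge3$ and is known in particular cases; see [AGP]. For uniform graph homomorphisms $\mathbb Z^d\to\mathbb Z$ it is known for large $d$ [P].

### New results

Call an even function $U:\mathbb R\to[0,\infty]$ a **monotone potential** if it is nondecreasing on $[0,\infty)$, satisfies $\int e^{-U}<\infty$, and is normalized by $U(0+)=0$. Put $\ell_\Lambda=1$ if $d\ge3$, and $\ell_\Lambda=1+\log|\Lambda|$ if $d=2$.

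**Theorem A.** *Let $d\ge2$ and let $U_-\le U_+$ be monotone potentials. Then*
$$
\lim_{t\to\infty}\ \sup\ \mu_\Lambda\big(|\phi_v|>t\sqrt{\ell_\Lambda}\big)=0 .
$$
*The supremum is over all finite $\Lambda\subset\mathbb Z^d$, all $v\in\Lambda$, and all families of monotone potentials with $U_-\le U_e\le U_+$. If the $U_e$ are convex, the probability is at most $2e^{-ct}$ with $c=c(d,U_\pm)>0$.*

Taking $U_-=U_+=U$ covers every potential satisfying (2), up to an additive constant. It also covers the hammock potential, step potentials such as $\lfloor|s|\rfloor$, and every even convex $U$ with $0<\int e^{-U}<\infty$. The case $d=2$ extends [S, Theorem 1.2] in the same way.

**Theorem B.** *Let $d\ge3$ and let $U:\mathbb R\to\mathbb R$ be even and Borel, with*
$$
\int\big(e^{-dU}+e^{-2dU}\big)<\infty .
$$
*Then there is a translation-invariant Gibbs measure for the heights on $\mathbb R^{\mathbb Z^d}$. If also $\int|s|^me^{-dU(s)}ds<\infty$ for some $m>d2^d$, it can be chosen with $\mathbb E\phi_0^2<\infty$.*

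*The same holds for integer heights, with sums in place of integrals, for every even $U:\mathbb Z\to\mathbb R\cup\{+\infty\}$ with $0<\sum e^{-dU}<\infty$.*

Theorem B covers the whole class (1), for example the double well $\beta(s^2-1)^2$ at every $\beta>0$. The integer case includes uniform graph homomorphisms $\mathbb Z^d\to\mathbb Z$ for every $d\ge3$. The theorem follows from an inequality whose constant does not depend on the interaction.

**Theorem C.** *Let $d\ge3$. Let $X$ be a compact metric space with a finite nonzero reference measure. Let $W:X^2\to(0,\infty)$ be continuous and symmetric, and let $F$ be a continuous map from $X$ to a real Hilbert space. The spin system on $\mathbb Z^d$ with weight $\prod_{x\sim y}W(\sigma_x,\sigma_y)$ has a translation-invariant Gibbs measure such that*
$$
\sup_x\mathbb E\|F(\sigma_x)-F(\sigma_0)\|^2\le C_d\,\mathbb E\|F(\sigma_{e_1})-F(\sigma_0)\|^2, \tag{3}
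$$
*where $C_d$ depends only on $d$.*

**Scope.** Unlike [S], we work only on $\mathbb Z^d$, and edge-dependent potentials need the upper envelope $U_+$. Some such condition is necessary in our generality. Indeed, take hammock potentials and let the widths of the edges inside each $\ell^\infty$-sphere tend to zero; the surface becomes a one-dimensional random walk. For nonmonotone $U$ we prove localization in infinite volume only, and do not prove tightness of $\mu_\Lambda$.

### Methods and credit

For Theorem A we use the standard layer-cake decomposition (compare [BCS]) to write $\mu_\Lambda$ as a mixture of uniform measures on polytopes. We then apply the Helffer–Sjöstrand method in the Neumann form used by Klartag [K]. As in [D], the difficulty is that the Hessian of the energy degenerates. Here we recover a Dirichlet form from the boundary condition on those facets that local moves can reach. This requires nearly saturated edges to be rare, an idea from [MiP, CP]; we prove the rarity by an entropy argument.

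For Theorem C we use the monotonicity of the spectral measure along axes and diagonals that follows from reflection positivity, as in Aizenman and Duminil-Copin [AD, §5]. Chaining these monotonicities replaces Gaussian domination. The different mirrors require different tori, and we reconcile them using convexity of the pressure. Qiu [Q] recently used both kinds of mirror to prove rotational invariance of two-point functions, and selected a suitable state of the $O(N)$ model by a variational argument. Our Lemma 7 serves the same purpose.

## 2. Proof of Theorem A

Fix $\Lambda$, $v$ and $(U_e)$. All parameters below are chosen independently of these data. Constants $c,C$ depend only on $d$, and distances are graph distances. Vectors in $\mathbb R^\Lambda$ are extended by zero to $\mathbb Z^d$.

### 2.1 Reduction to polytopes

Let $\varrho_e>0$ be a random variable, with law $\pi_e$, such that $P(\varrho_e\ge s)=e^{-U_e(s)}$ for almost every $s>0$. For *widths* $r=(r_e)_{e\in E_\Lambda}$ put
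$$
K_r=\{\phi\in\mathbb R^\Lambda:|\nabla_e\phi|\le r_e\text{ for all }e\in E_\Lambda\}.
$$
Let $\mathbb P$ be the probability measure proportional to $1\{\phi\in K_r\}\,d\phi\prod_e\pi_e(dr_e)$. Its $\phi$-marginal is $\mu_\Lambda$.

Given $r$, the law $\mathbb P_r$ of $\phi$ is uniform on the symmetric convex polytope $K_r$. Its linear images are therefore even and log-concave. Given $\phi$, the widths are independent, and $r_e$ is distributed as $\varrho_e$ conditioned on $\varrho_e\ge|\nabla_e\phi|$. Hence
$$
\mathbb P(r_e\le t\mid\phi)\le\omega(t):=1-e^{-U_+(2t)},\qquad \omega(0+)=0. \tag{4}
$$
The *slack* of $e\in E_\Lambda$ is $s_e=r_e-|\nabla_e\phi|$.

**Lemma 1.** *For every $\varepsilon>0$ there are $M,\delta>0$, depending only on $\varepsilon,d,U_\pm$, such that for all $S\subset E_\Lambda$,*
$$
\mathbb P(r_e>M\ \ \forall e\in S)\le\varepsilon^{|S|},\qquad \mathbb P(s_e<\delta\ \ \forall e\in S)\le\varepsilon^{|S|}.
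$$

*Proof.* Given the other widths, the law of $r_e$ is proportional to $\operatorname{vol}(K_r)\,\pi_e(dr_e)$. Slicing by the value of $\nabla_e\phi$ expresses $\operatorname{vol}(K_r)$ as the integral over $[-r_e,r_e]$ of a fixed even log-concave function. So $\operatorname{vol}(K_r)/r_e$ is nonincreasing in $r_e$, and the conditional law is dominated by the size-biased law of $\varrho_e$. The conditional probability that $r_e>M$ is thus at most
$$
\frac{E[\varrho_e;\varrho_e>M]}{E\varrho_e}\le\frac{2\int_{M/2}^\infty e^{-U_-}}{\int_0^\infty e^{-U_+}} .
$$
This tends to $0$ as $M\to\infty$, which gives the first bound.

For the second bound, note that any $S$ contains $c|S|$ edges at mutual distance at least $2$. After changing $\varepsilon$, we may assume that $S$ itself is so separated. For $e\in S$ choose an endpoint $x_e\in\Lambda$ and put $m_e=\min_{e'\ni x_e}r_{e'}$.

Fix $r$. Each $|\nabla_{e'}\phi|$ has a nonincreasing density on $[0,r_{e'}]$, so $\mathbb P_r(s_{e'}\le t)\le t/r_{e'}$. Hence $\min_{e'\ni x_e}s_{e'}$ dominates the uniform law on $[0,m_e/(2d)]$. Given all other heights, $\phi_{x_e}$ is uniform on an interval of length at least twice this minimum. Its conditional differential entropy therefore satisfies
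$$
h(\phi_{x_e}\mid\phi_{\Lambda\setminus\{x_e\}})\ge\log(m_e/d)-1 .
$$

Let $S'=\{e\in S:m_e>\sqrt\delta\}$ and $Y=(\nabla_e\phi)_{e\in S'}$. Only the coordinate $Y_e$ involves $\phi_{x_e}$. The chain rule, and the fact that conditioning reduces entropy, give
$$
h(Y)\ge|S'|\big(\log(\sqrt\delta/d)-1\big).
$$
A log-concave density on $\mathbb R^k$ with entropy $h$ is bounded by $\exp(k-h)$ [BM, Proposition I.2]. So the density of $Y$ is at most $(8d/\sqrt\delta)^{|S'|}$. The conditions $s_e<\delta$ confine $Y$ to a set of volume at most $(2\delta)^{|S'|}$. Consequently
$$
\mathbb P_r(s_e<\delta\ \ \forall e\in S)\le\prod_{e\in S}\big(16d\sqrt\delta+1\{m_e\le\sqrt\delta\}\big).
$$
The variables $m_e$ involve disjoint sets of edges, so they are independent given $\phi$. By (4), the expectation of the right side is at most $(16d\sqrt\delta+2d\,\omega(\sqrt\delta))^{|S|}$. Take $\delta$ small. ∎

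### 2.2 Good edges

Fix $\delta$ so that the second bound of Lemma 1 holds with $\varepsilon=(12d)^{-2}$. For parameters $M$ and $n$ we use the following terms.

- An edge is *tight* if it lies in $E_\Lambda$ and $s_e<\delta$.
- An edge is *wide* if it lies in $E_\Lambda$ and $r_e>M$.
- A vertex is *bad* if it starts a self-avoiding path of $n$ edges, at least half of them tight.
- An edge of $\mathbb Z^d$ is *good* if it is not wide and has no bad endpoint.

If $x_1,\dots,x_j$ have mutual distances greater than $2n$, their paths are disjoint. A union bound over the paths and their subsets of tight edges gives
$$
\mathbb P(x_1,\dots,x_j\text{ are bad})\le\big((2d)^n2^n(12d)^{-n}\big)^j=3^{-nj}. \tag{5}
$$

**Lemma 2.** *For every $\eta>0$ there is $M$ such that, for all large $n$, the event*
$$
\mathcal G=\Big\{w_v^2\le C\ell_\Lambda\sum_{e\text{ good}}(\nabla_ew)^2\ \text{ for all }w\in\mathbb R^\Lambda\Big\}
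$$
*has probability at least $1-\eta$.*

*Proof.* By a *cutset* we mean a finite minimal set of edges separating $v$ from infinity. We use the standard Peierls facts (see [Ti]). A cutset of size $k$ is connected when edges within distance $C$ are declared adjacent, and it lies within distance $Ck$ of $v$. In particular there are at most $C^k$ such cutsets.

By Lemma 1, the probability that some cutset has at least a quarter of its edges wide is at most $\sum_{k\ge1}(2C\varepsilon^{1/4})^k$. Here $\varepsilon\to0$ as $M\to\infty$. Choose $M$ to make this sum at most $\eta/2$.

Suppose next that at least a quarter of the edges of a cutset of size $k$ have a bad endpoint. Greedy selection yields $j=\lceil ck/n^d\rceil$ bad endpoints at mutual distances greater than $2n$. Order them along a traversal of a spanning tree of the cutset, and put $x_0=v$. Then
$$
\sum_{i=1}^j|x_i-x_{i-1}|\le Ck\le Rj,\qquad R=C'n^d .
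$$
The number of sequences satisfying this inequality is at most
$$
\sum_{x_1,\dots,x_j\in\mathbb Z^d}\exp\Big(j-\frac1R\sum_i|x_i-x_{i-1}|\Big)\le(CR^d)^j .
$$
By (5), such a cutset exists with probability at most $\sum_{j\ge1}(Cn^{d^2}3^{-n})^j$. This is at most $\eta/2$ for large $n$.

So, with probability at least $1-\eta$, at least half of the edges of every cutset are good. We show that this implies $\mathcal G$, by a form of Thomassen's isoperimetric criterion [Th].

Assume $w_v>0$. For $0\le t<w_v$, let $A_t\subset\Lambda$ be the component of $v$ in $\{w>t\}$. The edges from $A_t$ to the infinite component of its complement form a cutset. By the isoperimetric inequality it has at least $|A_t|^{(d-1)/d}$ edges, and $w$ crosses the level $t$ along each of them.

Let $I_i=\{t:2^i\le|A_t|<2^{i+1}\}$. Let $a_{e,i}$ be the length of the part of $I_i$ lying between the values of $w$ at the endpoints of $e$. Put $D_i=\sum_{e\text{ good}}a_{e,i}^2$, so that $\sum_iD_i\le\sum_{e\text{ good}}(\nabla_ew)^2$.

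The sets $A_t$ with $t\in I_i$ are nested, so together they meet at most $4d\,2^i$ edges. Integrating over $t\in I_i$ and applying Cauchy–Schwarz gives
$$
\tfrac12\,2^{i(d-1)/d}|I_i|\le(4d\,2^iD_i)^{1/2}.
$$
Since $w_v=\sum_i|I_i|$, another application of Cauchy–Schwarz gives
$$
w_v^2\le C\sum_{0\le i\le\log_2|\Lambda|}2^{-i(d-2)/d}\cdot\sum_iD_i\le C\ell_\Lambda\sum_{e\text{ good}}(\nabla_ew)^2 .\qquad∎
$$

### 2.3 A vector field tangent to the polytope

Fix $r$ and write $K=K_r$. Let $p$ be the density of $\phi_v$ under $\mathbb P_r$. Where $p(t)>0$, put
$$
\tau(t)=\mathbb P_r(\phi_v>|t|)/p(t).
$$

We use the following classical fact [Gr, §§3.1.1 and 3.2.1]. Let $D$ be a bounded convex open set and let $g\in L^2(D)$ have mean zero. Then the Neumann problem $-\Delta\psi=g$, $\partial_\nu\psi=0$ has a solution $\psi\in H^2(D)$, and
$$
\sum_{x,y}\int_D(\partial_x\partial_y\psi)^2\le\int_Dg^2 . \tag{6}
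$$
For smooth $D$ this follows from Reilly's identity, whose boundary term has a sign by convexity. For general $D$, extend $g$ by zero, approximate $D$ from outside by smooth convex domains, and take a weak limit in $H^2(D)$.

**Lemma 3.** *For each $\lambda\in(0,1)$ there is $w\in H^1(K;\mathbb R^\Lambda)$, tangent to $\partial K$ in the sense of traces, such that*
$$
\mathbb E_r\sum_{x\in\Lambda}\sum_{y\in\Lambda\setminus\{v\}}(\partial_yw_x)^2\le1,\qquad
\mathbb E_r\big(w_v-\tau(\phi_v)\big)^2\le\lambda\operatorname{diam}(K)^2 . \tag{7}
$$

*Proof.* Let $T$ multiply the $v$-coordinate by $\sqrt\lambda$ and fix the others. On the interior of $T^{-1}K$, solve the Neumann problem with $g$ equal to the sign of the $v$-coordinate. This $g$ has mean zero by symmetry. Set
$$
w(\phi)=T\,(\operatorname{grad}\psi)(T^{-1}\phi).
$$
Then $w$ is tangent to $\partial K$ and $\operatorname{div}w=-\operatorname{sgn}\phi_v$.

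For $y\ne v$ we have $\partial_yw_v=\sqrt\lambda\,\partial_v\partial_y\psi$, and $\partial_yw_x=\partial_x\partial_y\psi$ when $x\neq v$. So (6) gives the first bound in (7), and also
$$
\mathbb E_r\sum_{y\ne v}(\partial_yw_v)^2\le\lambda .
$$

For smooth $\zeta$, the divergence theorem gives
$$
\mathbb E_r[\zeta'(\phi_v)w_v]=\mathbb E_r[\zeta(\phi_v)\operatorname{sgn}\phi_v]=\int\zeta'(t)\,\mathbb P_r(\phi_v>|t|)\,dt .
$$
Hence $\mathbb E_r[w_v\mid\phi_v]=\tau(\phi_v)$. The Poincaré constant of a convex set is at most its squared diameter [PW]. Applying this on the slices $K\cap\{\phi_v=t\}$ gives the second bound. ∎

### 2.4 Exposed edges

Fix $\eta>0$ and take $M$ from Lemma 2. Fix an integer $N>2M/\delta$, and then $n\ge2N$ large enough for Lemma 2. Constants $C_\eta$ may depend on $d,\delta,N,n$.

Let $\mathcal U$ be the set of functions $u:\mathbb Z^d\to\{0,\dots,N\}$ that vanish on $\Lambda^c\cup\{v\}$ and are supported in some ball of radius $n$. For $\phi$ in the interior of $K$, call $e\in E_\Lambda$ **exposed** if there are $u\in\mathcal U$ and $t\in(0,\delta)$ with
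$$
\phi+tu\in K,\qquad|\nabla_e(\phi+tu)|=r_e . \tag{8}
$$

**Lemma 4.** *The field of Lemma 3 satisfies $\mathbb E_r\sum_{e\text{ exposed}}(\nabla_ew)^2\le C_\eta$.*

*Proof.* Fix $e$ and $u$. Condition (8) forces $\nabla_eu\ne0$, and it places $\phi+tu$ on the face $K\cap\{\nabla_e\phi=r_e\operatorname{sgn}\nabla_eu\}$. If this face is not a facet, the set of such $\phi$ is null.

If it is a facet, tangency says that the function $g=\nabla_ew$ has zero trace on it. Integrate along segments parallel to $u$ that end on the facet. The one-dimensional Poincaré inequality gives
$$
\mathbb E_r\big[g^2;\ (8)\text{ holds for some }t\in(0,\delta)\big]\le\delta^2\,\mathbb E_r(\partial_ug)^2\le\delta^2\|u\|_2^2\ \mathbb E_r\sum_{y\ne v}(\partial_yg)^2 .
$$
The last step uses $u_v=0$. For each $e$, at most $C_\eta$ functions $u\in\mathcal U$ have $\nabla_eu\neq0$, and each has $\|u\|_2^2\le C_\eta$. Sum over $u$ and $e$ and apply (7). ∎

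**Lemma 5.** *Suppose $\operatorname{dist}(v,\Lambda^c)>2n+2$. For every $\phi$ in the interior of $K$ and every $w\in\mathbb R^\Lambda$,*
$$
\sum_{e\text{ good}}(\nabla_ew)^2\le C_\eta\sum_{e\text{ exposed}}(\nabla_ew)^2 .
$$

*Proof.* Only edges in $E_\Lambda$ contribute. Let $e=\{a,b\}\in E_\Lambda$ be good. Let $d_*(x)$ be the least number of non-tight edges on a path from $\{a,b\}$ to $x$, and put $\chi=(N-d_*)_+$. Then $\chi(a)=\chi(b)=N$. Moreover $\chi$ is constant across tight edges and changes by at most $1$ across the others.

If $\chi(x)>0$, some self-avoiding path from $a$ or $b$ to $x$ has fewer than $N\le n/2$ non-tight edges. Neither $a$ nor $b$ is bad, so this path has fewer than $n$ edges. Thus $\chi$ is supported in the ball $B(a,n)$.

Let $Q_e$ be the graph of exposed edges inside $B(a,n+1)$, and let $A$ be the component of $a$ in $Q_e$. We claim that $A$ contains $b$ or meets $\Lambda^c\cup\{v\}$.

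Suppose not. Then $u=\chi1_A$ belongs to $\mathcal U$, and $|\nabla_eu|=N$. So the ray $\phi+tu$ reaches $\partial K$ at a time
$$
0<t\le2r_e/N<\delta .
$$
At that time some edge $e'$ satisfies (8). This edge is exposed and has $\nabla_{e'}u\ne0$, so it has an endpoint in $A\cap B(a,n)$. It therefore belongs to $Q_e$, and both its endpoints lie in $A$. Hence $\nabla_{e'}u=\nabla_{e'}\chi\ne0$, so $e'$ is not tight and $|\nabla_{e'}u|=1$. Saturating $e'$ then takes time at least $s_{e'}\ge\delta$, a contradiction.

The same claim holds with $a$ and $b$ exchanged. The ball $B(a,n+1)$ cannot contain both $v$ and a point of $\Lambda^c$. So either $a$ and $b$ lie in one component of $Q_e$, or both their components meet $\Lambda^c$, where $w=0$. In either case
$$
|\nabla_ew|\le\sum_{e'\in Q_e}|\nabla_{e'}w| .
$$
Square and sum over $e$. The graphs $Q_e$ have size and overlap bounded in terms of $d$ and $n$, which gives the lemma. ∎

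### 2.5 Conclusion

If $\operatorname{dist}(v,\Lambda^c)\le2n+2$, then $|\phi_v|$ is at most a sum of $2n+2$ widths. Such sums are uniformly tight by Lemma 1.

Otherwise, Lemmas 4 and 5 give $\mathbb E_r[w_v^2;\mathcal G]\le C_\eta\ell_\Lambda$. Letting $\lambda\to0$ in (7), with $r$ fixed, yields
$$
\mathbb E_r[\tau(\phi_v)^2;\mathcal G]\le C_\eta\ell_\Lambda . \tag{9}
$$

By Lemma 2, with probability at least $1-2\eta$ the widths satisfy $\mathbb P_r(\mathcal G)\ge1/2$. Fix such an $r$. The numerator of $\tau(\phi_v)$ is uniformly distributed on $[0,1/2]$, and $p\le p(0)$. So $\tau(\phi_v)\ge1/(8p(0))$ with probability at least $3/4$. This event meets $\mathcal G$ in probability at least $1/4$, and (9) gives
$$
p(0)\ge\big(16\sqrt{C_\eta\ell_\Lambda}\big)^{-1}.
$$

The function $t\mapsto\mathbb P_r(|\phi_v|>t)$ is log-concave on $[0,\infty)$, with value $1$ and slope $-2p(0)$ at $0$. It is therefore at most $e^{-2p(0)t}$. Averaging over $r$,
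$$
\mu_\Lambda\big(|\phi_v|>t\sqrt{\ell_\Lambda}\big)\le2\eta+\exp\big(-t/(8\sqrt{C_\eta})\big).
$$
Letting $t\to\infty$ and then $\eta\to0$ proves tightness.

If the $U_e$ are convex, the left side is itself log-concave in $t$, by Prékopa's theorem. It is at most $1/2$ at some $t_0=t_0(d,U_\pm)$, and hence at most $2\cdot2^{-t/t_0}$ for all $t\ge0$. This proves Theorem A. ∎

## 3. Proof of Theorem C

### 3.1 Perturbed models and mirrors

For an even $J\in\ell^1(\mathbb Z^d)$, the *$J$-model* has formal weight
$$
\prod_{x\sim y}W(\sigma_x,\sigma_y)\ \exp\Big(\sum_{x,y}J(x-y)\langle F(\sigma_x),F(\sigma_y)\rangle\Big).
$$
On a discrete torus $\mathsf T$ we use the periodization $J^{\mathsf T}$ of $J$. As the shortest period tends to infinity, the conditional kernels converge uniformly. So weak limits of the torus measures are translation-invariant Gibbs measures of the $J$-model.

For a translation-invariant $\mu$, write
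$$
G_\mu(x)=\mathbb E_\mu\langle F(\sigma_0),F(\sigma_x)\rangle=\int_{\mathbb T^d}e^{ik\cdot x}\,S_\mu(dk),\qquad\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d .
$$
The spectral measure $S_\mu$ is positive and even, with mass at most $\sup\|F\|^2$.

Translation-invariant Gibbs measures are tangent to the pressure $\mathsf p$ [Ge, Theorems 15.39 and 16.14]. That is, if $\mu$ is such a measure for $J$, then
$$
\mathsf p(J')\ge\mathsf p(J)+\sum_x(J'-J)(x)\,G_\mu(x)\quad\text{for all }J'.
$$
Let $\mu'$ be such a measure for $J'$. Adding the two tangent inequalities gives
$$
\int(\widehat J-\widehat{J'})\,dS_\mu\ge\int(\widehat J-\widehat{J'})\,dS_{\mu'}, \tag{10}
$$
where $\widehat J(k)=\sum_xJ(x)e^{ik\cdot x}$.

Fix $\alpha\in\{e_1,\,e_1+e_2,\dots,e_1+e_d\}$. Let $\theta$ be the orthogonal reflection in $\alpha^\perp$, and put $\Pi=\mathbb Z^d\cap\alpha^\perp$. The *$\alpha$-tori* are
$$
\mathsf T=\mathbb Z^d/\,2L(\mathbb Z\alpha+\Pi),\qquad L\ge2 .
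$$
For $\alpha=e_1$ these are the usual cubic tori.

On $\mathsf T$, the level $x\cdot\alpha$ is defined modulo $2H$, where $H=L\,\alpha\cdot\alpha$. The reflection $\theta$ fixes every point of $\mathsf T_0=\{x\cdot\alpha\in\{0,H\}\}$. It exchanges $\mathsf T_+=\{0<x\cdot\alpha<H\}$ with the remaining part $\mathsf T_-$. The level changes by at most $1$ along an edge, so no edge joins $\mathsf T_+$ to $\mathsf T_-$.

Call an even, $\theta$-invariant $J$ **admissible** if the matrix $(J^{\mathsf T}(x-\theta y))_{x,y\in\mathsf T_+}$ is positive semidefinite on every $\alpha$-torus. Admissible kernels form a closed convex cone in $\ell^1$.

For admissible $J$, the torus measure is $\theta$-invariant and *reflection positive*: $\mathbb E[Y\cdot\theta Y]\ge0$ for bounded real functions $Y$ of the spins in $\mathsf T_0\cup\mathsf T_+$. This is the standard argument of [FILS]. Given the spins on $\mathsf T_0$, the two halves carry mirror-image weights and are coupled only by
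$$
\exp\Big(2\sum_{x,y\in\mathsf T_+}J^{\mathsf T}(x-\theta y)\langle F(\sigma_x),F(\sigma_{\theta y})\rangle\Big).
$$
This is the exponential of a positive semidefinite kernel, so it is positive semidefinite.

Apply this to the components of $\sum_xg(x)F(\sigma_x)$ and let $L\to\infty$. The spectral measure $S$ of any limit is $\theta$-invariant and satisfies
$$
\int\widehat g(k)\,\overline{\widehat g(\theta k)}\,S(dk)\ge0\quad\text{for all }g\text{ finitely supported in }\{x\cdot\alpha\ge0\}. \tag{11}
$$

### 3.2 Monotonicity of spectral measures

Regard $\Omega=(-1,1)^d$ as a subset of $\mathbb T^d$. Write $k\in\Omega$ as $k=q+u\alpha$, with $q\perp\alpha$ and $u\in(-1,1)$. Call a finite measure $S$ **$\alpha$-increasing** if
$$
\int_\Omega\big[\xi(k-t\alpha)-\xi(k)\big](1-\cos u)\,S(dk)\ge0 \tag{12}
$$
whenever $t\ge0$, the function $\xi\ge0$ is continuous with compact support in $\Omega\cap\{u>0\}$, and $\operatorname{supp}\xi+t\alpha\subset\Omega$.

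**Lemma 6.** *A $\theta$-invariant finite measure satisfying (11) is $\alpha$-increasing.*

*Proof.* The map $(q,u)\mapsto q+u\alpha$ embeds $(\Omega\cap\alpha^\perp)\times(\mathbb R/2\pi\mathbb Z)$ in $\mathbb T^d$ as an open tube containing $\Omega$. For $\alpha=e_1+e_j$, it is injective because $k_1-k_j=2q_1\in(-2,2)$ determines $q_1$.

Let $\psi\ge0$ be continuous with compact support in $\Omega\cap\alpha^\perp$. Extend functions on the tube by zero. The function $\sqrt{\psi(q)}\,e^{-inq_1}$ is continuous on $\mathbb T^d$ and invariant under translation by $\mathbb R\alpha$. It is therefore a uniform limit of trigonometric polynomials with frequencies in $\Pi$. Multiplying by $e^{ink_1}$ shows that $\sqrt{\psi(q)}\,e^{inu}$ is a uniform limit of polynomials with frequencies in $\{x\cdot\alpha=n\}$.

So (11) applies with $\sqrt{\psi(q)}\sum_{n\ge0}c_ne^{inu}$ in place of $\widehat g$, for finitely many real $c_n$. It gives
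$$
\sum_{m,n\ge0}c_mc_na_{m+n}\ge0,\qquad a_n=\int\psi(q)e^{inu}\,dS .
$$
The sequence $(a_n)$ is bounded, and it is real and even by $\theta$-invariance. By Hamburger's theorem and boundedness, $a_n=\int_{[-1,1]}z^{|n|}\nu(dz)$ for a positive measure $\nu$.

Thus the $u$-marginal of $\psi S$ is a mixture of Poisson kernels, together with possible atoms at $0$ and $\pi$. On $(0,\pi)$, the $u$-marginal of $\psi(q)(1-\cos u)S$ has density
$$
\frac1{2\pi}\int_{(-1,1)}\frac{(1-z^2)(1-\cos u)}{(1-z)^2+2z(1-\cos u)}\,\nu(dz),
$$
which is nondecreasing in $u$. This proves the inequality in (12), integrated over the tube, for $\xi=\psi(q)\zeta(u)$ with $\zeta\ge0$ supported in $(0,\pi-t)$. By a partition of unity, every $\xi$ allowed in (12) is a uniform limit of finite sums of such products. ∎

### 3.3 One state for all mirrors

Let $P$ be the step distribution of simple random walk, and let $\gamma(k)=\widehat P(k)=\frac1d\sum_i\cos k_i$. Put
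$$
R_t=\sum_{n\ge0}t^nP^{*n},\qquad \widehat R_t=\frac1{1-t\gamma},\qquad J_0=\sum_{j\ge1}2^{-j}R_{2^{-j}} .
$$

**Lemma 7.** *For each of the $d$ choices of $\alpha$, the kernel $J_0$ is admissible. Moreover, let $\varepsilon>0$ and let $\mu$ be a Gibbs measure of the $\varepsilon J_0$-model that is invariant under all automorphisms of $\mathbb Z^d$. Then $S_\mu$ is $\alpha$-increasing for each $\alpha$.*

*Proof. Step 1: admissible perturbations.* On an $\alpha$-torus, the centred Gaussian field $(Z_x)$ with covariance $R_t^{\mathsf T}$ has a nearest-neighbour density. Given its values on $\mathsf T_0$, its two halves are independent mirror copies. It is therefore reflection positive, and so are the fields $Z_x\pm Z_{x+y}$ for $y\in\Pi$. Hence their covariances
$$
R_t\quad\text{and}\quad\big(2\delta_0\pm(\delta_y+\delta_{-y})\big)*R_t
$$
are admissible. In particular $J_0$ is admissible. Taking nonnegative combinations, $(\|A\|_1\delta_0-A)*R_t$ is admissible for every real, even, finitely supported $A$ on $\Pi$.

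Let $\mathcal L$ be the linear span of the kernels $A*R_{2^{-j}}$, with $A$ as above and $j\ge1$. It follows that for each $V\in\mathcal L$, the kernel $\varepsilon J_0-sV$ is admissible for some $s>0$.

*Step 2: approximation.* Let $\mathcal A$ be the uniform closure of $\{\widehat V:V\in\mathcal L\}$. As $t\to0$,
$$
t^{-n}\Big(\widehat R_t-\sum_{m<n}t^m\gamma^m\Big)\to\gamma^n\quad\text{uniformly}.
$$
By induction, $\widehat A\gamma^n\in\mathcal A$ for all $A$ and all $n\ge0$. So $\mathcal A$ contains the closed algebra generated by $\gamma$ and the functions $\cos(k\cdot y)$, $y\in\Pi$. By Stone–Weierstrass, it contains every continuous real function that is constant on the joint level sets of these generators.

We identify the joint level set of a point $k=q+u\alpha\in\Omega$. Suppose $\cos(k'\cdot y)=\cos(k\cdot y)$ for all $y\in\Pi$. By linear independence of characters, one of $\pm k'$ defines the same character of $\Pi$ as $k$. That point has the form $q+u'\alpha$. On this circle,
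$$
\gamma(q+u'\alpha)=a(q)+b(q)\cos u',
$$
where $b=1/d$ if $\alpha=e_1$, and $b=(2/d)\cos q_1>0$ otherwise. So $\gamma(k')=\gamma(k)$ forces $u'=\pm u$. The joint level set of $k$ is thus $\{\pm k,\pm\theta k\}$.

Let $\Xi$ be the integrand of (12), extended by zero and averaged over the four maps $\pm1,\pm\theta$. It is constant on the joint level sets that meet $\Omega$, and it vanishes on the others. Hence $\Xi\in\mathcal A$.

*Step 3: comparison.* Given $\eta>0$, choose $V\in\mathcal L$ with $\|\widehat V-\Xi\|_\infty\le\eta$. Choose $s>0$ such that $J'=\varepsilon J_0-sV$ is admissible. Let $\mu'$ be a limit of the $J'$-model on $\alpha$-tori. By Lemma 6, $\int\Xi\,dS_{\mu'}\ge0$. By (10), $\int\widehat V\,dS_\mu\ge\int\widehat V\,dS_{\mu'}$. Therefore
$$
\int\Xi\,dS_\mu\ge-2\eta\sup\|F\|^2 .
$$
Let $\eta\to0$. Since $S_\mu$ is invariant under $\pm1$ and $\pm\theta$, this is (12). ∎

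### 3.4 The infrared bound

**Lemma 8.** *Let $d\ge3$. Suppose that $S$ is invariant under signed permutations of the coordinates and is $\alpha$-increasing for all $d$ choices of $\alpha$. Then*
$$
S(\mathbb T^d\setminus\{0\})\le C_d\,\mathcal E,\qquad\text{where }\mathcal E=\int(1-\cos k_1)\,dS .
$$

*Proof.* By approximation from above, (12) also holds when $\xi$ is the indicator of a compact set satisfying the same support conditions. For $0<\rho\le1/16$ let
$$
B=\{k:\ \rho/2\le k_1\le\rho,\ \|k\|_\infty\le\rho\}.
$$
Translate $B$ first by $t_1e_1$, with $t_1\in[1/4,1/2]$. Then translate successively by $t_j(e_1+e_j)$, with $t_j\in[0,1/(4d)]$, for $j=2,\dots,d$. All the resulting sets lie in $\Omega$.

Apply (12) to each translation. In the first, $1-\cos u\ge c\rho^2$ on the set being moved. In each later one, $u=(k_1+k_j)/2\ge3/32$ on the set being moved, so $1-\cos u\ge c$. Since always $1-\cos u\le2$, we obtain
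$$
\rho^2S(B)\le C\,S(B+y),\qquad y=t_1e_1+\sum_{j\ge2}t_j(e_1+e_j).
$$

The vectors $y$ fill a parallelepiped whose volume depends only on $d$. Each $B+y$ lies in $\Omega\cap\{k_1\ge1/4\}$. Integrating over $y$ and using Fubini's theorem,
$$
\rho^2S(B)\le C\operatorname{vol}(B)\,S(\Omega\cap\{k_1\ge1/4\})\le C\rho^d\mathcal E .
$$
By symmetry, the shell $\{\rho/2\le\|k\|_\infty\le\rho\}$ has mass at most $C\rho^{d-2}\mathcal E$. These bounds are summable over $\rho=2^{-i}$, $i\ge4$, because $d\ge3$.

On the rest of $\mathbb T^d\setminus\{0\}$ we have $\sum_i(1-\cos k_i)\ge c$. So that set also has mass at most $C\mathcal E$. ∎

**Proof of Theorem C.** Let $\mu_\varepsilon$ be a subsequential limit of the $\varepsilon J_0$-model on cubic tori. It is invariant under all automorphisms of $\mathbb Z^d$. By Lemmas 7 and 8,
$$
\mathbb E_{\mu_\varepsilon}\|F(\sigma_x)-F(\sigma_0)\|^2=2\int(1-\cos k\cdot x)\,dS_{\mu_\varepsilon}\le4S_{\mu_\varepsilon}(\mathbb T^d\setminus\{0\})\le C\,\mathbb E_{\mu_\varepsilon}\|F(\sigma_{e_1})-F(\sigma_0)\|^2 .
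$$
Any subsequential limit of $\mu_\varepsilon$ as $\varepsilon\to0$ is a translation-invariant Gibbs measure of the unperturbed model, and it satisfies (3). ∎

We call a measure constructed in this way a *selected state* for $F$.

## 4. Proof of Theorem B

Put $f=e^{-U}\in L^d\cap L^{2d}$. We approximate $\mathbb R$ by the circles $X_n=\mathbb R/2n\mathbb Z$, identified with $[-n,n)$ and equipped with Lebesgue measure. On $X_n$, $|s|$ denotes the distance to $0$.

Let $\beta_n$ be an even continuous probability density supported in $[-1/n,1/n]$. On $[-n,n]$ define
$$
f_n=\beta_n*(f1_{[1-n,\,n-1]})+e^{-2n}.
$$
This is a positive, even, continuous function on $X_n$. Extended by zero to $\mathbb R$, it converges to $f$ in $L^d$ and in $L^{2d}$. By Young's inequality,
$$
\|f_n1_{|s|>t}\|_d\le b(t):=\|f1_{|s|>t-1}\|_d+e^{-t}, \tag{13}
$$
and $b(t)\to0$ as $t\to\infty$. We apply Theorem C with $W(s,s')=f_n(s-s')$.

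**Step 1: convergence of the Gibbs kernels.** For finite $\Lambda$, a bounded continuous local function $g$, and boundary values $\xi$, put
$$
I(g;\xi)=\int_{\mathbb R^\Lambda}g(\phi)\prod_{e\in E_\Lambda}f(\nabla_e\phi)\,d\phi_\Lambda,\qquad\phi=\xi\text{ off }\Lambda .
$$
Define $I_n(g;\xi)$ in the same way using $X_n$ and $f_n$. We claim that $I(g;\cdot)$ is finite and continuous, and that $I_n(g;\cdot)\to I(g;\cdot)$ locally uniformly.

On $\mathbb R$ or on $X_n$, arbitrary functions $f_e$ satisfy
$$
\int\prod_{e\in E_\Lambda}|f_e(\nabla_e\phi)|\,d\phi_\Lambda\le\prod_{e\in E_\Lambda}\max(\|f_e\|_d,\|f_e\|_{2d}). \tag{14}
$$
To see this, apply Hölder's inequality with one factor for each of the $d$ edge directions. Each factor splits over the maximal segments of $\Lambda$ in that direction. A segment contributes one value of a convolution of at least two functions $|f_e|^d$. Young's inequality bounds this value by the product of two $L^2$ norms and the remaining $L^1$ norms.

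If $f$ and $f_n$ are both replaced by one function $\tilde f\in C_c(\mathbb R)$, then $I$ is continuous, and $I_n=I$ on bounded sets of $\xi$ for large $n$. By (14) and multilinearity, this replacement changes $I$ and $I_n$ by a uniformly small amount when $\tilde f$ is close to $f$ in $L^d\cap L^{2d}$ and $n$ is large. The claim follows.

Since $f>0$, we also have $I(1;\xi)>0$ for every $\xi$.

**Step 2: a uniform bound on gradients.** Put $\kappa=2^{1-d}$. We show that for large $n$, every selected state $\mu_n$ on $X_n$, for any $F$, satisfies
$$
\mu_n(|\sigma_{e_1}-\sigma_0|>t)\le C\,b(t)^\kappa, \tag{15}
$$
where $C$ depends only on $d$ and $U$.

The $\varepsilon J_0$-model on the cubic torus $\mathsf T$ of side $2L$ is reflection positive in all coordinate planes through sites. We apply the chessboard estimate ([FILS]; [B, Theorem 5.8]) with unit cubes. It bounds the probability of $\{|\sigma_{e_1}-\sigma_0|>t\}$ by $(Z_t/Z)^{1/|\mathsf T|}$. Here $Z$ is the partition function, and $Z_t$ is its restriction to the event that $|\nabla_e\sigma|>t$ on every edge parallel to $e_1$ whose other coordinates are all even. These edges fill a fraction $\kappa$ of the lines in direction $e_1$.

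The perturbation $\varepsilon J_0$ changes this bound by a factor that tends to $1$ as $\varepsilon\to0$, uniformly in $L$. So it suffices to estimate $Z_t$ and $Z$ at $\varepsilon=0$.

For $Z_t$, apply Hölder's inequality over directions again. A cycle of length $2L$ with edge weight $\varphi\ge0$ has integral at most $2n\|\varphi\|_\infty\|\varphi\|_1^{2L-1}$. Together with (13), this gives
$$
\limsup_{L\to\infty}Z_t^{1/|\mathsf T|}\le\|f_n\|_d^{\,d-\kappa}\,b(t)^\kappa .
$$

For $Z$, restrict the spins on the even sublattice to $[-1,1]$. By Step 1 with $\Lambda$ a single site, each odd spin then contributes at least a positive constant, uniformly in large $n$. Hence $Z^{1/|\mathsf T|}\ge c>0$.

The event in (15) is open, so the bound passes to the weak limits. This proves (15). In particular, there is a finite random variable $Y$ that stochastically dominates $|\sigma_{e_1}-\sigma_0|$ for all large $n$ and all $F$.

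**Step 3: a uniform bound on all height differences.** Choose $a_j\uparrow\infty$ with $\mathbb E\min(Y/a_j,1)\le2^{-j}$. Define a continuous map from $X_n$ to a finite direct sum of copies of $L^2(X_n)$ by
$$
F(s)=\big((2a_j)^{-1/2}\,1_{[s,s+a_j]}\big)_{j:\,a_j\le n}.
$$
Then
$$
\|F(s)-F(s')\|^2=\sum_{j:\,a_j\le n}\min(|s-s'|/a_j,1).
$$
Let $\mu_n$ be a selected state for this $F$. The right side of (3) is at most $C_d$. Markov's inequality therefore gives
$$
\mu_n(|\sigma_x-\sigma_0|>a_j)\le C_d/j\qquad\text{for all }x\text{ and }j. \tag{16}
$$
When $a_j>n$, the event in (16) is empty.

Under the additional moment assumption, $b(t)=O(t^{-m/d})$ and $m\kappa/d>2$. So we can take $\mathbb EY^2<\infty$. In this case we use instead $F(s)=(n/\pi)e^{i\pi s/n}\in\mathbb R^2$. Since $\frac2\pi|s-s'|\le\|F(s)-F(s')\|\le|s-s'|$, inequality (3) gives
$$
\sup_x\mathbb E_{\mu_n}|\sigma_x-\sigma_0|^2\le C\,\mathbb EY^2 . \tag{17}
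$$

**Step 4: passage to the line.** Let $\sigma\sim\mu_n$, and let $z_n$ be an independent uniform point of $\{-n,\dots,n\}^d$. Define a real-valued field by
$$
\phi^n_x=\sigma_x-\sigma_{z_n}\in[-n,n).
$$
By (16) or (17), these fields are tight in $\mathbb R^{\mathbb Z^d}$. Let $\phi$ be a subsequential limit in law.

A fixed lattice translation changes the law of $\phi^n$ by $O(1/n)$ in total variation. So $\phi$ is translation invariant. Under (17), Fatou's lemma gives $\mathbb E\phi_0^2<\infty$.

The Gibbs kernels on $X_n$ commute with rotations of the circle. Hence, conditionally on any value $z_n\notin\Lambda$, the field $\phi^n$ satisfies the DLR equation of the circle model in $\Lambda$. Therefore
$$
\mathbb E\,g(\phi^n)=\mathbb E\,\frac{I_n(g;\phi^n)}{I_n(1;\phi^n)}+o(1).
$$
The ratios are bounded by $\|g\|_\infty$. By Step 1 they converge locally uniformly to the continuous function $I(g;\cdot)/I(1;\cdot)$. Thus
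$$
\mathbb E\,g(\phi)=\mathbb E\,\frac{I(g;\phi)}{I(1;\phi)}
$$
for all $\Lambda$ and $g$. These are the DLR equations, so the real-valued case is proved.

**Integer heights.** Take $X_n=\mathbb Z/2n\mathbb Z$ with counting measure, take $f_n=f+e^{-2n}$ on $X_n$, and note that $\ell^d\subset\ell^{2d}$. Use the restrictions of the same maps $F$. Positivity of $f$ was used in only two places.

The first is the lower bound on $Z$. Here we set the even spins to $0$, so each odd spin contributes $\sum f_n^{2d}\ge c>0$.

The second is the positivity of $I(1;\phi)$. Apply the argument of Step 2 to the event $\{f(\sigma_{e_1}-\sigma_0)=0\}$. Its probability is at most $C\big(e^{-2n}(2n)^{1/d}\big)^\kappa$, which tends to $0$. So every edge of the limit field has positive weight almost surely, and hence $I(1;\phi)>0$ almost surely. The finite-dimensional marginals now converge in total variation, so this suffices for the limit in Step 4. ∎
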